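# Reducing Reachability in Minor-Free Digraphs to Linear Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Boolean dimension of a relation is the least number of linear orders from which it can be recovered by a Boolean function. We prove that reachability has bounded Boolean dimension on every class of digraphs that excludes a fixed minor. Equivalently, posets whose cover graphs lie in a proper minor-closed class have bounded Boolean dimension. This answers a question of Joret, Micek, Pilipczuk and Walczak, which extends a problem of Nešetřil and Pudlák from 1989.

## 1 Introduction

Imagine a large network of dependencies in which one repeatedly asks whether one vertex can reach another. If the network is a tree directed away from its root, two numbers per vertex are enough. Search the tree once from left to right and once from right to left. Then $u$ reaches $v$ iff $u$ is discovered before $v$ both times.

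More generally, the *Boolean dimension* $\operatorname{bdim}(R)$ of a relation $R$ on a finite set is the least $k\ge1$ for which there are linear orders $<_1,\dots,<_k$ and a Boolean function $\varphi$ with
$$(u,v)\in R\iff \varphi\bigl([u<_1v],\dots,[u<_kv]\bigr)=1\qquad\text{for all }u\ne v .$$
For posets the notion is due to Gambosi, Nešetřil and Talamo [GNT90]. It is an instance of Chandoo's *algebraic reductions* [Cha18], which express a graph as a Boolean combination of boundedly many graphs from a simpler class. Our result is the following.

**Theorem 1.1.** *For every $t$ there is a $c$ such that reachability has Boolean dimension at most $c$ in every digraph whose underlying graph has no $K_t$ minor. In particular, posets with $K_t$-minor-free cover graphs have Boolean dimension at most $c$.*

**Earlier Work.** Posets with planar diagrams have unbounded dimension in the usual sense [Kel81]. Nešetřil and Pudlák [NP89] asked whether their Boolean dimension is bounded. Felsner, Mészáros and Micek [FMM20] proved a bound for cover graphs of bounded tree-width. Joret, Micek, Pilipczuk and Walczak [JMPW23] extended this to bounded clique-width and raised the question for all proper minor-closed classes. Blake, Micek and Trotter [BMT22] obtained the bound 10 for planar cover graphs with a unique minimal element. Bounded Boolean dimension gives reachability labels of $O(\log n)$ bits. For comparison, Thorup's labels for planar digraphs have $O(\log^2n)$ bits [Tho04].

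**Approach.** We describe a relation by first-order formulas over ordered structures, and combine the descriptions by algebraic reductions in the sense of [Cha18]. Here the orders are tours around spanning trees of a plane graph. Quantifiers may be used freely within one tour, while different tours are combined only by Boolean functions. This normal form is stronger than bounded Boolean dimension. The extra strength lets us pass through vortices, surfaces and clique-sums.

Several ingredients have precursors. The layering is Thorup's [Tho04], and the pair of opposite searches goes back to Kameda [Kam75]. Decompositions into planar $st$-graphs are used in [HRT15], and the hierarchy in Lemma 5.7 resembles the shadows of [BMT22]. Cutting almost embedded graphs along few paths follows [AG06]. Substitution is used for Boolean dimension in [MMT20] and for twin-width in [BT23].

**Overview of the Paper.** Section 2 collects the cited theorems. Section 3 reduces relations of bounded twin-width to linear orders. Section 4 introduces the normal form, and Section 5 establishes it for planar digraphs. Section 6 contains the central step, which adds a vortex. Section 7 treats surfaces and clique-sums and proves Theorem 1.1.

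## 2 Preliminaries

**General Notation.** Graphs are finite and may have parallel edges. We write $u\le v$ if $u$ reaches $v$, allowing $u=v$. A DAG is an acyclic digraph. Components and spanning trees refer to the underlying graph.A *rectangle* is a relation $U\times V$. The *pullback* of $R$ along a map $\pi$ is $\{(u,v)\mid(\pi u,\pi v)\in R\}$. Two disjoint pairs in a linear or cyclic order *alternate* if they interleave.

*Bounded* means bounded in terms of the constants in the hypotheses. Every Boolean combination below has a bounded number of arguments.

**Boolean Dimension.** Take a rooted tree with a relation on the children of each inner node. Their *substitution* is the relation on the leaves that decides $(u,v)$ by the two children of the lowest common ancestor above $u$ and $v$.

**Lemma 2.1.** *Bounded Boolean dimension is preserved by Boolean combinations, substitutions and pullbacks. Rectangles have bounded Boolean dimension.*

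*Proof.* For Boolean combinations, list all the orders together.

For a substitution, let every node $z$ use $k$ orders and a function $\varphi_z$. Form the $k$ lexicographic orders on the leaves. For each $\sigma\in\{0,1\}^k$ add another lexicographic order, which uses the first order of $z$ if $\varphi_z(\sigma)=1$ and its reverse otherwise. These $k+2^k$ comparisons reveal both the arguments and the truth table at the lowest common ancestor.

A pullback is a substitution of complete or empty relations into $R$. A rectangle is a pullback of a relation on four elements. ∎

**Twin-Width.** A relation has twin-width at most $d$ if one can go from the trivial partition to the partition into singletons, splitting one part in two at each step, subject to the following condition. For each part $A$ there are always at most $d$ other parts $B$ such that the relation is nonconstant on $A\times B$ or on $B\times A$.

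The *rank* of a zone $I\times J$ of a relation is the larger of its numbers of distinct rows and distinct columns. The *grid rank* of a relation on an ordered set is the largest $k$ such that the rows and the columns can each be divided into $k$ intervals with all $k^2$ zones of rank at least $k$. We call relations of bounded grid rank *tame*. We use two theorems.

- A class of ordered binary structures has bounded twin-width iff it has bounded grid rank [BGO+24].
- First-order interpretations preserve bounded twin-width [BKTW22].

**Lemma 2.2.** *The following relations are tame.*

1. *A relation defined by a fixed first-order formula from the order, unary predicates and boundedly many tame relations.*
2. *A relation such that, for all intervals $I_1<I_2<I_3<J_1<J_2<J_3$, some zone $I_i\times J_i$ and some zone $J_i\times I_i$ have bounded rank.*
3. *A relation that contains $(a,d)$ whenever it contains alternating pairs $(a,c)$ and $(b,d)$.*
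4. *A union of any number of uniformly tame relations on disjoint sets, if pairs from different sets never alternate.*
5. *A relation that is tame with respect to a second order $<'$, if $<'$ is itself tame.*

*Proof.* (1) By the bipartite Ramsey theorem, boundedly many tame relations together form a structure of bounded grid rank. Now apply the two cited theorems.

(2) In a division into $2k$ row intervals and $2k$ column intervals, some $k$ row intervals all precede, or all follow, some $k$ column intervals. Apply this with $k=3$.

(3) We verify (2). We may assume that there are related pairs $(a,c)\in I_1\times J_1$ and $(a',c')\in I_3\times J_3$. Let $b$ be a nonzero row and $d$ a nonzero column of $I_2\times J_2$. The hypothesis gives first $(b,c')$ and $(a,d)$, and then $(b,d)$. So the middle zone is a rectangle. The zones $J_i\times I_i$ are symmetric.

(4) Take $k$ row and $k$ column intervals as in the proof of (2), with all zones nonempty. A related pair in zone $(1,1)$ alternates with every related pair in the zones $(i,j)$ with $i,j\ge2$. Hence all these pairs belong to one member of the union.

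(5) Concatenate two copies of the set, ordered by $<$ and by $<'$. If the bijection between them had a $k\times k$ grid of nonempty zones, the two orders would realize every permutation of $k$ elements. For large $k$ this contradicts the tameness of $<'$. So the bijection is tame, and (1) applies. ∎

**Layers and Pointers.** Fix a vertex $r$ of a connected DAG, and let $L_0$ be the set reachable from $r$. For odd $i$, let $L_i$ consist of the new vertices that reach $L_{<i}$. For even $i>0$, let it consist of the new vertices reachable from $L_{<i}$. Each $L_{\le i}$ is connected. Edges between different layers run from an odd layer to a neighboring even layer, so a directed path meets at most two layers.

Given an ordered set of targets in a DAG, map each vertex to the first target it reaches, if there is one. We call such a map an *extremal pointer*. A vertex different from its pointer has an out-neighbor with the same pointer. Choosing one gives an in-forest in which the pointer is the map to the root.

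A *planar $st$-graph* is a plane DAG with a unique source $s$ and a unique sink $t$ on a common face. Every face is bounded by two directed paths, its *sides*. The sides of the common face run from $s$ to $t$ [TT86].

**Graph Minors.** A graph is *$k$-almost embeddable* if, after deleting at most $k$ *apices*, it is a union $\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_p$ with $p\le k$ and the following properties.

- $\Gamma_0$ is embedded in a compact connected surface of Euler genus at most $k$ with $p$ boundary circles.
- The *vortices* $\Gamma_1,\dots,\Gamma_p$ are disjoint, and $\Gamma_i$ meets $\Gamma_0$ exactly in the vertices on the $i$-th circle.
- $\Gamma_i$ has a path-decomposition $(B_x)$, indexed by these vertices in their order on the circle, with $x\in B_x$ and $|B_x|\le k$.

For every $t$ there is a $k$ such that each $K_t$-minor-free graph has a tree-decomposition of adhesion at most $k$ with $k$-almost embeddable torsos [RS03]. Conversely, $k$-almost embeddable graphs exclude a complete minor of size depending only on $k$ [JW13].

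## 3 Relations of Bounded Twin-Width

We need that bounded twin-width implies bounded Boolean dimension. The induction is easier if rows and columns are partitioned separately.

**Definition 3.1.** A *system* consists of a set $X$, subsets $R,C\subseteq X$, an irreflexive relation $M\subseteq R\times C$, and partitions of $R$ and of $C$ at times $0,\dots,N$. The partitions start with one part and end with singletons. Each part is the union of at most two parts of the next time. Row parts and column parts count as different objects, so an element of $R\cap C$ has two *roles*.

A *cell* $E$ is the product of a row part and a column part, its *sides*, at some time $t(E)$. It is *mixed* if $M$ is nonconstant on it. It is *live* if it is mixed or contains a pair $(x,x)$, and *dead* otherwise.

At each time the live cells are the edges of a bipartite graph on the parts, and distances refer to this graph. The *ball* of a cell consists of the parts within distance 4 of one of its sides. The *width* of the system is the largest size of the ball of a mixed cell.

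A cell containing a live cell is live. Hence distances do not increase when we go back in time.

**Lemma 3.2.** *There is a function $f$ such that $\operatorname{bdim}(M)\le f(m)$ in every system of width at most $m$.*

*Proof.* If the cell at time 0 is not mixed, then $M$ is a rectangle. This includes the case $m=0$. Otherwise we use induction on $m$.

*Step 1: a tree of cells.* Let $E$ be a live cell and $A$ a part at time at least $t(E)$. Say that $A$ is *inside* $E$ if it is contained in the corresponding side of $E$. Let $\delta_E(A)$ be the distance from $A$ to a part not inside $E$, possibly infinite. This value does not decrease when $A$ is refined.

If both sides of a live cell $F\subseteq E$ satisfy $\delta_E\ge a\ge1$, then
$$\delta_E(A)\ge\delta_F(A)+a-1\qquad\text{for all }A\text{ inside }F.\tag{3.1}$$
Indeed, a path from $A$ is still inside $F$ after $\delta_F(A)-1$ steps.

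Call $A$ *$E$-deep* if its time exceeds $t(E)$ and $\delta_E(A)\ge5$. The *children* of $E$ are the live cells with an $E$-deep side that are not contained in an earlier such cell. They are disjoint, and both sides of a child satisfy $\delta_E\ge4$. Starting with the cell at time 0 we obtain a tree, whose members we call *nodes*.

A pair $(x,y)\in E$ with $x\neq y$ *leaves* $E$ if both sides of the last live cell containing it are $E$-deep. In that case it lies in a child of $E$. Starting at the root, assign each pair to the first node that it does not leave. Let $M_E$ consist of the pairs of $M$ assigned to $E$. Then:

- (A) $M_E$ is constant on every dead cell, because all pairs of such a cell have the same last live cell.
- (B) A live cell with two $E$-deep sides contains no pair of $M_E$.

*Step 2: coloring.* We color only the nodes with $M_E\ne\emptyset$. These are mixed. Order them by time, breaking ties arbitrarily. A node $F$ *conflicts* with an earlier sibling $E$ if some pair of $M_E$ has its row or column in a part within distance 1 of $F$ at time $t(F)$.

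Fix such a part $A$, and let $G$ be the common parent. Let $\tau\le t(F)$ be the first time at which the part containing $A$ is $G$-deep, or $\tau=t(F)$ if there is none. The pair leaves $G$, so its cell at time $\tau$ is live. We also have $t(E)\le\tau$, so this cell lies in $E$ and determines $E$. The part containing $A$ at time $\tau$ is within distance 1 of a mixed cell and therefore has degree at most $m$.

Thus $F$ conflicts with at most $m^2$ earlier siblings. Color each set of siblings greedily, and add the depth in the tree modulo 4 to the color. This uses $4(m^2+1)$ colors. It suffices to treat the union of the relations $M_E$ of one color.

*Step 3: nesting.* Start with the partition of $X$ into singleton *blocks*, and process the nodes of this color from latest to earliest. At $E$, merge all blocks containing an element that occurs in $M_E$ into one block $X_E$. We show inductively:

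- (C) All roles of elements of $X_E$ lie in parts within distance 1 of $E$ at time $t(E)$.

Suppose the block $X_F$ is merged at $E$. A role of one of its elements is used by $M_E$. Let $A$ be the part containing this role at time $t(F)$. It is inside $E$ and, by (C), within distance 2 of both sides of $F$.

If $E$ has a parent $G$, then $\delta_G(A)\ge4$. Hence $F\subseteq G$, and $F$ is a proper descendant of $G$. By the coloring it is not a sibling of $E$. So $F$ is at least four levels deeper than $E$, which also holds if $E$ is the root.

Let $F_0$ be the ancestor of $F$ at the depth of $E$, and let $Q$ be its ancestor three levels below $F_0$. By (C), all roles of $X_F$ are inside the parent of $F$, and hence inside $Q$. By (3.1), both sides of $Q$ satisfy $\delta_{F_0}\ge10$.

We claim that $t(Q)>t(E)$. Otherwise a side of $E$ would be inside $Q$. This forces $E\subseteq F_0$ and thus $E=F_0$, although $t(Q)>t(F_0)$. So at time $t(E)$ all roles of $X_F$ are inside one live cell that shares a side with $E$. The two roles of a singleton block lie in adjacent parts. This proves (C).

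Every live cell sharing a side with $Q$ lies in $F_0$ and has two $F_0$-deep sides. It contains no pair of $M_E$: use (B) if $F_0=E$, and disjointness otherwise. Together with (A), this shows that all rows of $X_F$ are identical in $M_E$, that all its columns are identical, and that $M_E$ has no pair within $X_F$.

Choose a representative row and a representative column in each block merged at $E$, where they exist. Evaluating $M_E$ on these defines an irreflexive relation $M'_E$ on the blocks. The union of the $M_E$ is the intersection of $R\times C$ with a substitution of the $M'_E$, with the empty relation between the final blocks.

*Step 4: smaller width.* Split $M'_E$ according to the at most four cells contained in $E$ at time $t(E)+1$. Each piece is a system on the blocks, with the partitions induced on the representatives.

A live cell of this system corresponds to an originally live cell, unless it is live only because it contains the two representatives of a block $X_F$. In that case $Q$ meets $E$, so $F_0=E$. The cell is later than $Q$, so both of its sides satisfy $\delta_E\ge10$.

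A mixed cell of the new system corresponds by (A) to an originally mixed cell. By (B), one of its sides satisfies $\delta_E\le4$. Its original ball therefore contains a part not inside $E$, and all parts of that ball satisfy $\delta_E\le9$. The first fact removes a part from the ball. The second shows that the new live cells add none. So the new width is at most $m-1$, and induction with Lemma 2.1 completes the proof. ∎

**Corollary 3.3.** *Relations of bounded twin-width, and in particular tame relations, have bounded Boolean dimension.*

*Proof.* Delete the diagonal, and use a partition sequence of width $d$ for both rows and columns. Every part has degree at most $d+1$. ∎

## 4 Tours of Plane Graphs

A *corner* of a connected plane graph $P$ is an angle between consecutive edges at a vertex. An isolated vertex has one corner. Two corners are adjacent in the *corner graph* $\widehat P$ if they are consecutive around a vertex or along a face. This graph is planar.

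Walking around a spanning tree $S$ visits every corner once and traces a Hamiltonian cycle of $\widehat P$. Cutting this cycle anywhere gives a linear order, the *tour* of $S$.

**Definition 4.1.** A relation on $V(P)$ is *tame in $S$* if its pullback to the corners is tame in the tour of $S$. It is *good in $P$* if it is a Boolean combination of relations each of which is tame in some spanning tree.

The position of the cut does not matter. Neither does adding leaves or subdividing edges, as far as relations on the original vertices are concerned.

**Fact 4.2.** *The following relations are tame in $S$.*

1. *Lying in the same member of a family of disjoint subtrees of $S$.*
2. *Any set of directed edges of $P$ or of $\widehat P$.*
3. *The union over $i$ of reachability within $N_i$ among the vertices on one face of $N_i$. Here the $N_i$ are disjoint directed subgraphs of $P$, each spanned by a subtree of $S$.*

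*Proof.* Statement (1) follows from Lemma 2.2(4). In particular, belonging to the same vertex is tame, so we may represent a vertex by any of its corners.

For (2), intervals of the tour are connected in $\widehat P$. A $6\times6$ grid of nonempty zones would thus give a $K_{3,3}$ minor of $\widehat P$.

For (3), the corners of a face of $N_i$ occur in the tour in their cyclic order. Paths in $N_i$ with alternating ends on that face intersect. So Lemma 2.2(3) and (4) apply. ∎

By (3), ancestor relations of rooted subforests of $S$ are tame. So is an extremal pointer whose forest lies in $S$. We use these facts and Lemma 2.2(1) without further comment.

**Lemma 4.3.** *Let $Z_1,Z_2,\dots$ be the vertex sets of disjoint subtrees of $S$, and let $\pi_i(v)$ be the vertex of $Z_i$ closest to $v$ in $S$. Let the $R_i$ be uniformly good in connected subgraphs with vertex sets $Z_i$. Then the following relations are good in $P$:*

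- *the union of the $R_i$;*
- *the pullback of $R_1$ along $\pi_1$;*
- *the union of the relations $\{(u,v)\mid u\in Z_i,\ (u,\pi_i v)\in R_i\}$.*

*Proof.* Only boundedly many Boolean functions occur, so we may assume $R_i=\varphi(R_i^1,\dots,R_i^k)$ for a common $\varphi$. Fix $j$. In $S$, simultaneously replace each subtree on $Z_i$ by a tree in which $R_i^j$ is tame. This does not change the maps $\pi_i$.

By Lemma 2.2(4), the union $\bigcup_iR_i^j$ is tame in the new tree. For $u\in Z_i$, the vertex $\pi_i(v)$ is first-order definable from $u$, $v$, the ancestor relation and Fact 4.2(1). Now combine the results for $j=1,\dots,k$ by $\varphi$, and restrict to the appropriate pairs. ∎

**Lemma 4.4.** *Let $P+s$ be obtained from a connected plane graph $P$ by placing a vertex in a face and joining it to $P$. A relation on $V(P)$ that is good in $P+s$ is good in $P$.*

*Proof.* Let $S$ span $P+s$, and extend $S-s$ to a spanning tree $S'$ of $P$. In each component of $S-s$, mark the corner at which it was joined to $s$.

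The tour of $S$ visits these components in the order of the marked corners around a face of $P$. This is also their cyclic order in the tour of $S'$. Within a component the two tours agree cyclically. Hence the old order is first-order definable in the new one, and Lemma 2.2(5) applies. ∎

Given a relation $R$ and a set $X$ of ordered pairs, define $R^X$ on $X$ by
$$\bigl((x,y),(x',y')\bigr)\in R^X\iff(x,y')\in R .$$
Such relations arise at clique-sums. The next lemma is the reason for introducing goodness.

**Lemma 4.5.** *Let $R$ be good in $P$, regarded as a relation on corners. Let $\Lambda\supseteq\widehat P$ be a $K_h$-minor-free graph on the corners, and let $X$ be the set of pairs that are equal or adjacent in $\Lambda$. Then $R^X$ has bounded Boolean dimension.*

*Proof.* We may assume that $R$ is tame in one tour. Place $X$ after the corners, in lexicographic order. The first projection is monotone and therefore tame.

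Suppose the second projection has a $k\times k$ grid of nonempty zones, with $k\geq2$. Two consecutive intervals of $X$ in this grid cannot consist entirely of pairs with one common first coordinate. So every third interval gives pairwise disjoint intervals of first coordinates. As in Lemma 2.2(2), we find about $k/6$ of these that are disjoint from about $k/6$ column intervals. All these intervals are connected in $\Lambda$, so they form a complete bipartite minor. Thus $k$ is bounded.

Both projections are tame, hence so is $R^X$. Apply Corollary 3.3. ∎

## 5 Planar Digraphs

### 5.1 Opposite Searches

Let $H$ be a plane DAG in which every vertex is reachable from $s$, and fix a corner at $s$. The *clockwise search* is the depth-first search that starts at this corner and scans the edges at each vertex clockwise, beginning after the edge by which the vertex was discovered. Call its tree $T$. The counterclockwise search gives a tree $T'$.

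Each search visits the corners along the tour of its tree. Non-tree edges are called *chords*. The ends of two chords do not alternate. Since $H$ is acyclic, the head of a chord is finished before its tail end is scanned.

For a corner $e$ at a vertex $p$, let $Y(e)$ be the set of vertices discovered after $e$ and before $p$ is finished.

**Fact 5.1.** *Suppose every chord whose tail end is scanned between $e$ and the finish of $p$ has its head end after $e$. Then no edge leaves $Y(e)$, and all out-edges of $p$ after $e$ lead into $Y(e)$.*

*Proof.* This is clear for tree edges. The head of one of these chords is finished before $p$, so it is not active at $e$. It has an edge end after $e$, so it is discovered after $e$. ∎

Call $e$ *shielded* in a search if no chord that has an end scanned while $p$ is active has its ends on opposite sides of $e$.

**Lemma 5.2.** *If a corner $e$ at $p$ is shielded in both searches, then every vertex reachable from $p$ is a descendant of $p$ in $T$ or in $T'$.*

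*Proof.* Assume $p\ne s$. By Fact 5.1 it suffices to show that each out-edge of $p$ comes after $e$ in one of the searches.

No chord enters $p$ before $e$, since its tail end would come after $e$. So the clockwise arc from the $T$-parent edge to $e$ contains no further in-edge. The counterclockwise search therefore reaches $e$ before it scans any out-edge in that arc. ∎

Call $H$ *unwrapped* if in the clockwise search no chord enters a vertex before one of its outgoing tree edges. Note that the corner directly after the head end of a chord satisfies the hypothesis of Fact 5.1, because chords do not alternate. So in an unwrapped graph no chord enters a vertex before any of its out-edges.

**Lemma 5.3.** *If $H$ is unwrapped, then $\le$ is good in $H$.*

*Proof.* Write $u\prec v$ if $u$ is finished after $v$ in both searches. The order $\preceq$ is good and extends $\le$. We first show
$$u\prec v,\quad u\not\le v,\quad u\le w\qquad\Longrightarrow\qquad w\prec v.\tag{5.1}$$

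Let $D$ be induced by the vertices that reach $v$, and let $f$ be the face of $D$ containing the starting corner. No vertex of $D$ is finished before $v$. Since $H$ is unwrapped, the only edges of $D$ scanned before $v$ is discovered are those of its $T$-path. Thus this path runs along $f$, and all out-edges of $v$ lie in $f$.

So $D$ is a planar $st$-graph, and the counterclockwise search follows the other side of $f$ to $v$. The edges leaving $D$ that are scanned before $v$ is finished, in at least one search, are exactly those in $f$. Consequently a vertex $u\notin D$ satisfies $u\prec v$ iff it does not lie in $f$. No edge enters $D$, which proves (5.1).

Next we partition $H$ recursively into connected classes. Given a connected set $U$ that no edge leaves, starting with $U=V(H)$, choose a $\preceq$-maximal vertex $w\in U$. Form the class $C=\{u\in U\mid u\le w\}$. By (5.1),
$$u\in C,\quad v\in U,\quad u\preceq v\qquad\Longrightarrow\qquad u\le v.\tag{5.2}$$

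Recurse on each component $U'$ of $U\setminus C$. Some edge leads from $C$ to $U'$. Choose the vertex $w'$ for $U'$ to be maximal among the vertices of $U'$ reachable from $C$. By (5.2), any $v\in U'$ with $w'\prec v$ is also reachable from $C$. So $w'$ is maximal in all of $U'$, and its class is adjacent to $C$.

Join spanning trees of the classes by these adjacencies. For $u\in C$, we have $u\le v$ iff $u\preceq v$ and $v\in U$. The last condition says that the class of $u$ is an ancestor of the class of $v$, and this is tame in the resulting tree. ∎

### 5.2 Paths to the Outer Face

Let $P$ be a connected plane DAG. Designate some vertices on the outer face as *ports*, each with a chosen outer corner. Attach a new sink $r$ in the outer face. Order the ports along that face starting from $r$, and form the layers from $L_0=\{r\}$.

A *slab* is a component of a layer. In an even layer, the *cores* are the components of the set of vertices that reach a port. In an odd layer, they are the components of the set of vertices reachable from a port.

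A spanning tree is *admissible* if every slab and every core is spanned by a subtree. A forest within the layers extends to an admissible tree if each of its trees meets the cores in a connected set. This holds for in-forests in odd layers, for out-forests in even layers, and for forests whose trees lie within a core or avoid all cores.

Everything in this subsection has a dual, obtained by reversing the edges and exchanging odd and even.

Let $K$ be a core in an even layer $L_j$. For $w\in K$, let $a(w)$ and $b(w)$ be the first and last port that $w$ reaches. Both are extremal pointers within $K$. If $w$ reaches the port $c$, a *fence through $w$ to $c$* is a path from $r$ within $L_{<j}$, continued by a directed path within $L_j$ through $w$ to $c$.

**Lemma 5.4.** *A vertex $w\in K$ reaches all ports of $K$ between $a(w)$ and $b(w)$, and no other ports. If $w'\in K$ and $a(w)<a(w')\le b(w')<b(w)$ in the port order, then $w$ reaches $w'$.*

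*Proof.* A fence to a port between $a(w)$ and $b(w)$ meets the paths from $w$ to these two ports. This gives the first statement. For the second, take a fence through $w'$ to $a(w')$. The meeting point precedes $w'$, since otherwise $w'$ would reach $a(w)$ or $b(w)$. ∎

**Lemma 5.5.** *For $k=1,2$ there are a relation $A_k\subseteq{\le}$ and a partial map $w_k$ into the even cores, with $u\le w_k(u)$, such that the following holds.*

1. *If $u$ reaches a port $x$, then $(u,x)\in A_k$ or $w_k(u)\le x$ for some $k$.*
2. *Each of $A_1,A_2,w_1,w_2$ is tame in every admissible tree that contains a certain in-forest of the odd layers.*
3. *The relation "$z$ lies in the core of $w_k(u)$" is tame in every admissible tree.*

*Proof.* For odd $i$, contract $L_{<i}$ to a vertex and run both searches backwards from it through $L_i$, starting at the outer corner of $r$. Doing this for all odd $i$ gives in-forests $F_1,F_2$ of the odd layers.

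Suppose a path leads from $u\in L_i$ to a port in $L_i\cup L_{i+1}$, and let $y$ be its last vertex in $L_i$. In the searched graph, a corner of $y$ lies on the same face as the starting corner. It is therefore shielded, and Lemma 5.2 gives:
$$y\text{ is an ancestor of }u\text{ in }F_1\text{ or in }F_2.\tag{5.3}$$

Put $(u,x)$ into $A_k$ if $u\in L_i$ has an $F_k$-ancestor that equals $x$, or that has an out-neighbor in $L_{i+1}$ reaching $x$. This out-neighbor and $x$ lie on the outer face of their slab. So $A_k$ satisfies (2) by Fact 4.2.

All remaining paths to ports end in a core of an even layer $L_j$ and start in that core or in $L_{j+1}$. On even cores let $w_k$ be the identity.

Take the cores of $L_j$, add $L_{<j}$ contracted to a source, and join their ports to a new sink in the outer face. This is a planar $st$-graph, and each slab of $L_{j+1}$ lies in one of its faces. For $u$ in such a slab, let $w_k(u)$ be the first core vertex on the $k$-th side of that face that $u$ reaches by a path otherwise within $L_{j+1}$. This proves (1).

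As for extremal pointers, $w_k$ is given by an in-forest in the slab followed by a single edge. This proves (2). The core vertices of one side belong to a single core. That core depends only on the slab and on $k$, and is adjacent to the slab. Marking one edge per slab proves (3). ∎

### 5.3 Arbitrary Plane DAGs

**Lemma 5.6.** *Let $P$ be a connected plane DAG, and let $H$ be induced by the vertices reachable from $s$. If $\le$ on $H$ is good in $H$, then $\le$ on $V(P)\times V(H)$ is good in $P$.*

*Proof.* Subdivide the edges entering $H$. Call the new vertices ports, and write $h(x)\in H$ for the out-neighbor of a port $x$. The *entries* of $u\notin H$ are the vertices $h(x)$ with $u\le x$.

For each of the two searches of $H$, select the entry discovered first and the entry finished last. These are four extremal pointers. By Lemma 4.3, it is a good relation that one of them reaches $v$.

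Let $p$ be an entry that none of the four reaches. In either search, one entry is finished before $p$ is discovered, and another is discovered after $p$ is finished. The three entries are joined by paths outside $H$. Hence the corner at which $u$ enters $p$ is shielded.

By Lemma 5.2, it remains to show that the following relation is good, together with its counterpart for $T'$:
$$u\text{ reaches a port }x\text{ such that }h(x)\text{ is a }T\text{-ancestor of }v.\tag{5.4}$$

In each component of $P-H$ all ports lie on one face, so Section 5.2 applies. We use spanning trees consisting of $T$ and an admissible tree of each component, attached by one edge. The pairs in (5.4) with $(u,x)\in A_k$ form a relation that is tame in such a tree.

For the other pairs, $x$ ranges over the ports of one core within an interval determined by $w_k(u)$. Place each port $x$ in the tour of $T$ at the corner where its edge enters. The ports of a component split into at most two intervals, on each of which this placement is monotone. Treat each interval separately. Let $\alpha$ and $\beta$ be the first and last of its ports reached by $w_k(u)$, now in the tour of $T$.

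The descendants of $h(x)$ occupy an interval $I(x)$ of that tour, which contains the position of $x$. Let $x^-$ and $x^+$ be the reached ports whose intervals extend furthest to the left and to the right. Then $v$ lies in some $I(x)$ iff it lies in $I(x^-)\cup I(x^+)$, or it lies between $\alpha$ and $\beta$ and one of the following holds:

- $v\in I(x)$ for a port $x$ of the same core and interval, placed between $\alpha$ and $v$;
- $v\in I(x)$ for such a port placed between $v$ and $\beta$.

This is a Boolean combination of conditions that each involve only one of $\alpha,\beta,x^-,x^+$. These four are extremal pointers within the core. Each condition is thus tame in a tree containing the forest of $w_k$ and the forest of that pointer. ∎

**Lemma 5.7.** *If every vertex of a plane DAG $H$ is reachable from $s$, then $\le$ is good in $H$.*

*Proof.* We construct a hierarchy of sets $Y$, each with a vertex $p_Y\notin Y$. Start with $Y=V(H)\setminus\{s\}$ and $p_Y=s$.

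Suppose a chord with tail in $Y\cup\{p_Y\}$ enters $q\in Y$ before an outgoing tree edge. Take the first such chord at $q$ and the corner $e$ directly after it. The *children* of $Y$ are the maximal sets $Y'=Y(e)$ obtained in this way, and $p_{Y'}=q$. By Fact 5.1, no edge leaves any of these sets.

Let $R_Y$ be $Y$ without its children. The vertices $p_{Y'}$ are distinct and lie in $R_Y$. The graph on $R_Y\cup\{p_Y\}$ is unwrapped.

The chord defining $Y'$ closes a cycle $C_{Y'}$ in $T$, all of whose vertices reach $p_{Y'}$. Call the side scanned between the ends of the chord its *inside*. The inside contains $Y'$, and all its vertices lie in $Y$. Hence
$$\text{if }u\notin Y\text{ reaches }Y',\text{ then }u\le p_{Y'}.\tag{5.5}$$

Let $N_{Y'}$ consist of the vertices of $R_Y$ that reach $Y'$ but not $p_{Y'}$. Everything reachable from such a vertex is inside $C_{Y'}$.

These sets are disjoint for different children. Otherwise the two chords would be nested, say that of $Y'$ within that of $Y''$, and a vertex of $Y''$ would be inside $C_{Y'}$. The head end of the inner chord would then be scanned during the discovery of $Y''$. This gives $p_{Y'}\in Y''\cup\{p_{Y''}\}$, a contradiction.

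Let $B_Y$ be the union of $\{p_Y\}$, $R_Y$ and the sets $R_{Y'}$ of all children. It spans a subtree of $T$. We claim that $\le$ on $R_Y\times B_Y$ is good in $H[B_Y]$.

Lemmas 5.3 and 4.3 cover the pairs within $R_Y$ and the pairs with $u\le p_{Y'}$ and $v\in R_{Y'}$. All other pairs are joined by a path in a component of some $N_{Y'}\cup R_{Y'}$. To such a component add $p_{Y'}$, keeping only its edges into $R_{Y'}$. Lemmas 5.3, 5.6 and 4.4 apply to it. The components are disjoint, so Lemma 4.3 proves the claim.

By (5.5), a vertex $u\in R_Y$ reaches $v$ iff it reaches the vertex of $B_Y$ closest to $v$ in $T$. The sets $B_Y$ whose depths in the hierarchy agree modulo 3 are disjoint. Three more applications of Lemma 4.3 finish the proof. ∎

**Theorem 5.8.** *Reachability is good in every connected plane DAG.*

*Proof.* Attach a new sink $r$ and form the layers. Let $Z$ be a component of $L_i\cup L_{i+1}$, where $i\ge2$ is even. Add $L_{<i}$ contracted to a source. By Lemmas 5.7, 5.6 and 4.4, the relation $\le$ on $Z\times(Z\cap L_i)$ is good in $Z$. For odd $i$, the dual argument treats $(Z\cap L_i)\times Z$.

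These relations cover all comparable pairs. For a fixed parity of $i$ the components are disjoint, so Lemma 4.3 applies. ∎

## 6 Vortices

Let $P$ be a connected plane DAG with ports, as in Section 5.2. Let $W$ be a digraph that shares exactly the ports with $P$. Assume that it has a path-decomposition $(B_x)$, indexed by the ports in order, with $x\in B_x$ and $|B_x|\le d$. Assume also that $P\cup W$ is acyclic.

In this section, $u\to v$ denotes reachability in $P$, and $u\Rightarrow v$ denotes reachability in $P\cup W$. Inequalities between ports refer to the port order. List each bag as $z_1(x)=x,z_2(x),\dots,z_d(x)$, allowing repetitions. A *jump* of a path is a subpath in $P$ between two consecutive ports of that path. A path can have arbitrarily many jumps, and this is the difficulty to be overcome.

**Fact 6.1.** *Let $Q$ be a path from a vertex of $B_x$ to a vertex of $B_y$.*

1. *If $c$ lies between $x$ and $y$, inclusively, and no jump of $Q$ passes over $c$, then $Q$ meets $B_c$.*
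2. *Let $A$ be a cyclic interval of ports with ends $c,c'$ that contains $x$ but not $y$. If no jump of $Q$ leaves $A$, then $Q$ meets $B_c\cup B_{c'}$.*

*Proof.* A path in $W$ meets every bag between the bags of its ends. ∎

**Lemma 6.2.** *For all $m,n$, the relation $z_m(x)\Rightarrow z_n(y)$ is tame in the port order, and hence in every spanning tree of $P$.*

*Proof.* First let $I,J$ be disjoint intervals with no directed path in $P$ from $I$ to $J$. Among the ports reachable from $I$ in $P$, let $c,c'$ be cyclically nearest to $J$ on its two sides. A jump into the open arc between them that contains $J$ would start in $I$, or meet a path from $I$ to $c$ or $c'$. Either is impossible by the choice of $c,c'$. So the zone $I\times J$ is a union of at most $2d$ rectangles, one for each vertex of $B_c\cup B_{c'}$.

Now take six intervals as in Lemma 2.2(2). We may assume that there are paths $a_1\to c_1$ from $I_1$ to $J_1$ and $a_3\to c_3$ from $I_3$ to $J_3$. Their ends alternate, so they meet in a vertex $q$.

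Consider a path from a bag of $I_2$ to a bag of $J_2$ that avoids the bags of $a_1,a_3,c_1,c_3$. It has a jump leaving $[a_1,a_3]$, which meets $a_1\to q$ or $a_3\to q$. So its first vertex reaches $q$. Dually, $q$ reaches its last vertex. Thus $I_2\times J_2$ is a union of at most $4d+1$ rectangles. The zones $J_i\times I_i$ are symmetric. ∎

Call a relation *admissibly good* if it is a Boolean combination of relations that are tame in admissible trees.

**Lemma 6.3.** *The relations $u\Rightarrow z_m(x)$ and $z_m(x)\Rightarrow v$ between vertices of $P$ and ports are admissibly good.*

*Proof.* By duality it suffices to treat the first. Apply Lemma 5.5 to the first port on the path. The case of $A_k$ gives a tame relation by Lemma 6.2.

Otherwise let $w=w_k(u)\in K$, $a=a(w)$ and $b=b(w)$. If $x\in[a,b]$, then by Lemma 5.4 we have $w\Rightarrow z_m(x)$ iff a port of $K$ in $[a,x]$, or one in $[x,b]$, reaches $z_m(x)$.

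Suppose $x\notin[a,b]$. No jump leaves $[a,b]$, because it would meet $w\to a$ or $w\to b$. Hence $w\Rightarrow z_m(x)$ iff $w\Rightarrow z\Rightarrow z_m(x)$ for some $z\in B_a\cup B_b$. The conditions $w\Rightarrow z_n(a(w))$ and $w\Rightarrow z_n(b(w))$ are unary predicates of $w$.

We have obtained a Boolean combination of conditions that each use only one of $a,b$. Each is tame in an admissible tree containing the forest of $w_k$ and the forest of that pointer. ∎

**Theorem 6.4.** *The relation $\Rightarrow$ on $V(P)$ is good in $P$.*

*Proof.* We cover $\Rightarrow$ by boundedly many good subrelations. The first is $\to$, by Theorem 5.8.

Any other path has a first and a last port. Apply Lemma 5.5 to its initial segment and the dual lemma to its final segment. Suppose both segments are covered by relations of the type $A_k$. Compose these two relations with reachability between ports. The result is tame in an admissible tree containing an in-forest of the odd layers and an out-forest of the even layers.

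By duality, we may now assume that $w\Rightarrow v$, where $w=w_k(u)$ lies in a core $K$ of an even layer $L_j$. Take a path from $w$ to $v$, and let $q$ be its last vertex in $K$.

*Case 1: the path uses an edge of $W$ after $q$.* An edge of $P$ leaving $K$ leads to a vertex that reaches no port. So $q$ is a port, and all later jumps avoid $K$.

Let $y$ be the last port of the path, and let $c_1,c_2$ be the ports of $K$ that cyclically precede and follow it. Since $K$ is connected, no later jump enters the open arc from $c_1$ to $c_2$. Therefore
$$u\Rightarrow z_m(c_i)\Rightarrow v\qquad\text{for some }i\in\{1,2\}\text{ and }m\le d.\tag{6.1}$$

The vertex $v$ is joined to $y$ outside $K$, so it lies in the outer face of $K$. The outer corners of the ports of $K$ divide this face into sectors, and $c_1,c_2$ bound the sector containing $v$.

In every admissible tour, $c_1$ and $c_2$ are the ports of $K$ that cyclically precede and follow $v$. Moreover, a vertex outside $K$ lies in the outer face of $K$ iff no non-tree edge of $K$ separates it from $r$ in the tour. By Lemma 5.5(3), the same two partial functions $c_1(u,v)$ and $c_2(u,v)$ are thus first-order definable in *every* admissible tree. Substituting them into the tame constituents given by Lemma 6.3 shows that (6.1) is good.

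*Case 2: the path stays in $P$ after $q$.* Then $v\in L_j$. If $v\in K$, put $w'=v$.

Otherwise the rest of the path lies in a face of the $st$-graph from the proof of Lemma 5.5, and $q$ lies on one of its sides. Let $w'\in K$ be the last vertex on that side that reaches $v$ by a path in $P$ otherwise avoiding the cores. For each of the two sides, the map $v\mapsto w'$ is given by an out-forest outside the cores of $L_j$ and one further edge.

In either case $w\Rightarrow w'\to v$, and we may assume $w\not\to w'$. The forests for $u\mapsto w$ and $v\mapsto w'$ are disjoint and avoid the even cores. We are therefore still free to choose the trees inside the even cores.

Let $f$ and $l$ be the first and last port of $K$. The condition $w\Rightarrow z\Rightarrow w'$ for some $z\in B_f\cup B_l$ is tame, since it uses only unary predicates and membership in the same core. So assume that a path $Q$ from $w$ to $w'$ avoids both bags.

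A path in $P$ that meets $K$ stays in $L_j$, and all its later ports lie in $K$. Since $K$ separates the other ports in $[f,l]$ from $r$, no jump leaves $[f,l]$. Hence all ports of $Q$ lie in $[f,l]$, and $Q$ avoids $L_{<j}$.

Put $a=a(w)$, $b=b(w)$, $a'=a(w')$ and $b'=b(w')$. Let $y$ be the first port on $Q$ with $y\to w'$. Let $x$ be the last port before it with $w\to x$, and let $Q'$ be the subpath from $x$ to $y$.

No jump of $Q'$ meets a fence through $w$. Meeting it before $w$ would create a cycle, and meeting it at or after $w$ would contradict the choice of $x$. Likewise, by acyclicity and the choice of $y$, no jump meets a fence through $w'$. Thus no jump of $Q'$ passes over any of $a,b,a',b'$.

We have $x\in[a,b]$. We also have $x\notin[a',b']$, for otherwise $w'\to x\Rightarrow w'$, so that $x=w'$ and $w\to w'$. By mirror symmetry assume $x>b'$. Then $b>b'$, and Lemma 5.4 gives $a'\le a$.

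We claim that $y\le a$. If $a<y\le b$, follow $y\to w'$ and then a fence from $w'$ back to $r$. This walk meets $w\to a$ or $w\to b$, which gives $w\to w'$. If $y>b$, the path $y\to w'\to b'$ meets a fence through $w$ to $b$. It does so before $w'$, because $w'\not\to b$. Depending on the position of the meeting point on the fence, we get $w\to w'$ or the cycle $w\Rightarrow y\to w$. This proves the claim.

So $Q'$ contains a vertex $z\in B_a$. Three possibilities remain. Each gives a condition that implies $w\Rightarrow w'$.

(i) *Suppose $y\le a'$.* Then $Q'$ continues from $z$ to a vertex $z'\in B_{a'}$. The condition $w\Rightarrow z\Rightarrow z'\Rightarrow w'$, with $z\in B_{a(w)}$ and $z'\in B_{a(w')}$, is tame if the tree contains the forest of the pointer $a$.

In the other two cases $y>a'$. Note that $y\in L_j\cup L_{j+1}$.

(ii) *Suppose $y\to c$ for a port $c<a'$ of $K$.* Any such path from a port $y>a'$ in $L_j\cup L_{j+1}$ meets a fence through $w'$ to $a'$. It does so before $w'$, since $w'\not\to c$. So the existence of $c$ already implies $y\to w'$. The condition that there are such $y,c$ with $w\Rightarrow z\Rightarrow y$ and $z\in B_{a(w)}$ is tame in the same tree as in (i). Here the layer of $y$ is specified by its index modulo 3.

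(iii) *Otherwise,* let $p$ be the first vertex of $L_j$ on the path $y\to w'$. Then $p\in K$ and $a(p)=a(w')$. By the dual of (5.3), $p$ is an ancestor of $w'$ in one of two fixed out-forests. The pointer $a$ is constant along the tree path from $p$ to $w'$.

Each fiber of $a$ is connected. Choose an admissible tree in which every fiber is spanned by a subtree containing all edges of that out-forest within the fiber. In this tree, both $a$ and the ancestor relation within fibers are tame. So is the relation "$y=p$, or $y\in L_{j+1}$ reaches an in-neighbor of $p$ within its slab", by Fact 4.2(3). Together with $w\Rightarrow z\Rightarrow y$ and $z\in B_{a(w)}$, this gives the last tame condition. ∎

## 7 Surfaces and Clique-Sums

### 7.1 Almost Embeddable Graphs

Let $\Gamma$ be almost embeddable with bounded parameters and no apices, on a surface $\Sigma$. Let $G$ be an acyclic orientation of a subgraph of $\Gamma$.

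We assume that the boundary vertices of $\Gamma_0$, again called *ports*, have degree at most one in $\Gamma_0$. To achieve this, subdivide each edge next to its boundary end, use the new vertices as ports, and move the old vertex into the vortex. Bags grow by at most one.

**Definition 7.1.** A *fiber system* for $Z\subseteq G$ is a family of disjoint connected subgraphs $F_z\ni z$ of $\Gamma$, one for each $z\in V(Z)$. A *tie* is a pair $(x,y)$ such that $F_x$ and $F_y$ are equal or adjacent. The *tie dimension* of a relation $R$ on $V(Z)$ is $\operatorname{bdim}(R^X)$, where $X$ is the set of ties.

Rectangles have bounded tie dimension, and Boolean combinations preserve it. So does pulling back along a partial map that sends ties to ties wherever it is defined on both ends. If only one end has an image $z$, send the tie to $(z,z)$ and intersect with a rectangle.

A *curve* is a cycle of $\Gamma_0$ or a path in $\Gamma_0$ between two ports. Let $\Sigma'$ be obtained from $\Sigma$ by cutting successively along disjoint curves, each nonseparating when it is cut. Every cut decreases twice the Euler genus plus the number of boundary circles. So the number of cuts is bounded.

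We consider subgraphs $Z\subseteq G$ that avoid these curves, and write $Z_0=Z\cap\Gamma_0$. Call $Z$ *flat* if $Z_0$ contains no nonseparating curve of $\Sigma'$.

**Lemma 7.2.** *If $Z$ is flat, then reachability in $Z$ has bounded tie dimension for every fiber system.*

*Proof.* Cap each boundary circle of $\Sigma'$ with a disk, whose center is joined to the ports of $Z$ on that circle. A path between different circles is nonseparating, so each component of the resulting graph has at most one center. All its cycles are separating, so its regular neighborhood is planar.

Thus the components of $Z_0$ without ports are plane. Those with ports can be drawn together in a disk, with the ports on its boundary. The port order is a concatenation of boundedly many segments of the original vortices, some of them reversed.

Only boundedly many vertices lie in bags at the ends of these segments. Paths through them are covered by rectangles. Delete the vortex edges at these vertices. The segments can then be concatenated to a single path-decomposition of bounded width.

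Next we form a connected plane DAG $P$ from the components with ports.

- Add an isolated port for each bag that lacks a port of $Z$.
- For each vortex vertex $z$ of $Z$ that is not a port, add consecutive ports $z^-,z^+$ at a bag containing $z$. Add the vortex edges $(z^-,z)$ and $(z,z^+)$.
- Join each two consecutive ports to a new common sink along the boundary.

None of this changes reachability between the old vertices, and Theorem 6.4 applies. Represent each such $z$ by $z^-$. The map $z^-\mapsto z^+$ is first-order definable in every tour. So reachability between the old vertices, transferred to their representatives, is good in $P$.

We now build the graph $\Lambda$ required by Lemma 4.5. Add the new vertices and edges to $\Gamma$. Replace each vertex of $P$ by its cycle of corners and each edge of $P$ by its two sides. Attach every other edge to the corner in which it lies on $\Sigma$, or to any corner if its end is a port.

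Away from the boundary this is a local operation on $\Sigma$. The corners of the ports and of the new sinks go into the vortices and increase their width by a constant. The boundedly many connections between different segments are accommodated by apices. The result is almost embeddable with bounded parameters, so it excludes a fixed minor.

Contract the rest of each fiber into the corners of its representative, and delete all remaining vertices that are not corners. This gives $\Lambda\supseteq\widehat P$ in which every tie is represented by equal or adjacent corners. Lemma 4.5 applies.

The same argument, with Theorem 5.8, treats each component without ports. It remains to take their union. The graph recording which components are joined by ties is a minor of $\Gamma$, so it has a proper coloring with boundedly many colors.

Put the ties within components into one class, and classify the others by the ordered pair of colors of their ends. On the first class the relation is a substitution. Within any other class it is empty. Between two different classes it is a pullback of reachability, which has bounded Boolean dimension because the first class contains all ties $(z,z)$. ∎

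**Theorem 7.3.** *Reachability in $Z$ has bounded tie dimension, whether or not $Z$ is flat.*

*Proof.* We use downward induction on the number of cuts. By Lemma 7.2 we may assume that $Z$ is not flat. By induction, the theorem holds for every subgraph of $Z$ that avoids some nonseparating curve of $Z_0$.

*Paths meeting a given directed path.* For a directed path $Q$ of $Z$, let its *hull* be induced by the vertices that both reach $Q$ and are reachable from $Q$ in $Z$. Disjoint subpaths of a directed path have disjoint hulls, by acyclicity.

Suppose the theorem holds for the hull of $Q$. Move each vertex that reaches $Q$ along the forest of its pointer to the first reachable vertex of $Q$, stopping at the hull. Dually, move each vertex reachable from $Q$ backwards to the hull. Outside the hull these two forests are disjoint. Merging fibers along them therefore gives a fiber system for the hull, and ties are sent to ties.

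Let $x$ reach $Q$, let $y$ be reachable from $Q$, and let $x',y'$ be their images. If a path from $x$ to $y$ meets $Q$, then $x'$ reaches $y'$ in the hull. Conversely, the latter implies that $x$ reaches $y$. So the pairs joined through $Q$ are covered by a subrelation of reachability of bounded tie dimension.

For arbitrary $Q$, take its longest initial segment with a flat hull. If this is not all of $Q$, let $q$ be the next vertex. Adding $q$ produces a hull with a nonseparating curve, which the hull of the segment after $q$ avoids. The theorem thus holds for the hulls of both segments, and paths through $q$ form a rectangle. So the conclusion of the previous paragraph holds for every $Q$.

*Finding a cut.* Take a component of $Z$ that contains a nonseparating curve. Form its layers from a root, chosen to be a port if the component has one. Let $i$ be least such that $L_{\le i}$ contains a nonseparating curve.

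The set $L_{\le i}$ has a spanning tree in which every root path meets each layer in a directed path. From each of its vertices in $Z_0$, follow the root path until it reaches a port or the root. This gives a forest in $Z_0$.

Every other edge of $Z_0[L_{\le i}]$ determines a curve together with this forest. These curves generate the first homology of that graph relative to its ports, over $\mathbb Z_2$. A curve is nonseparating iff its class in $H_1(\Sigma',\partial\Sigma';\mathbb Z_2)$ is nonzero. So one of them, say $C$, is nonseparating.

The vertices of $C$ lie on two root paths. Hence at most four directed paths cover its vertices in $L_{i-1}\cup L_i$. A directed path of $Z$ meets at most two consecutive layers. It therefore lies in the flat graph $Z[L_{<i}]$, or avoids $C$, or meets one of these four paths. All three cases have been treated. ∎

### 7.2 Proof of Theorem 1.1

Contracting the strong components preserves $K_t$-minor-freeness. By Lemma 2.1 we may assume that the digraph is acyclic and connected. Take a rooted tree-decomposition from [RS03], with nonempty adhesion sets of size at most $k$.

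For each bag, take the induced subgraph. Add the edge $(x,y)$ whenever $x\ne y$ lie in a common adhesion set of that bag and $x\le y$. This is an acyclic orientation of a subgraph of the torso, and its reachability relation is $\le$ restricted to the bag.

Paths through apices form rectangles. To the remaining graph apply Theorem 7.3, adding to $\Gamma$ an undirected parallel copy of every torso edge. Vertices subdividing these copies are placed in the fibers of their ends. We obtain:
$$\le^X\text{ has bounded Boolean dimension,}\tag{7.1}$$
where $X$ is the set of pairs that are equal or adjacent in the torso.

Attach every vertex $v$ as a new leaf to the highest node whose bag contains it, with adhesion set $\{v\}$. For each non-root node $c$, list the adhesion set between $c$ and its parent as $a_1(c),\dots,a_k(c)$, allowing repetitions.

For $u\ne v$, let $c$ and $c'$ be the children of their lowest common ancestor that lie above $u$ and $v$, respectively. A path from $u$ to $v$ meets the adhesion set of $c$, and from there on meets that of $c'$. Hence $u\le v$ iff for some $i,j\le k$
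$$u\le a_i(c),\qquad a_i(c)\le a_j(c'),\qquad a_j(c')\le v .$$
We regard each of these three conditions as a relation between $u$ and $v$.

The second relation is a substitution. Its local relation at each node is the pullback of (7.1) along $c\mapsto(a_i(c),a_j(c))$.

The first relation has bounded twin-width. To see this, classify the leaves below a node by the set of its adhesion vertices that they reach. For a fixed child, the class at the child determines the class at the parent. Build a partition sequence from the leaves upwards, absorbing the children of each node one at a time. Among the children absorbed so far, distinguish leaves only by their class at the parent and by the truth value of $u\le a_i(c)$. Forget this truth value after the last child.

At all times the parts fall into groups of at most $2^{k+2}$, and the relation is constant between any two parts from different groups. So Corollary 3.3 applies. The third relation is dual, and Lemma 2.1 completes the proof for digraphs.

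For a poset, orient the cover graph upwards. ∎

**Corollary 7.4.** *For every $t$, the transitive closures of $K_t$-minor-free digraphs reduce algebraically, in the sense of [Cha18], to the transitive closures of directed paths.*

*Proof.* Apply Theorem 1.1. Encoding the truth table in additional orders, as in Lemma 2.1, makes the Boolean function independent of the digraph. ∎

## 8 Summary and Open Questions

Reachability in a minor-free digraph is determined by the relative positions of two vertices in boundedly many linear orders. Storing these positions gives labels of $O(\log n)$ bits, whose decoder performs only a constant number of comparisons.

Our bound on the number of orders is very large. Lemma 3.2 loses an exponential in each step of its induction, and the first-order interpretations add further losses. Is the Boolean dimension of posets with $K_t$-minor-free cover graphs bounded by an elementary function of $t$? It would also be interesting to find a proof that avoids the structure theorem.
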